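\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Asymptotic ergodicity and Burgers turbulence for the isentropic Euler system with multiplicative noise}
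\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}:
We determine the long time statistics of a one-dimensional isentropic gas, without viscosity or damping, stirred by a weak white-in-time force of variance $\eps$. As $\eps\to0$ and $\eps^{1/3}t\to\infty$, the law of the two acoustic components, divided by $\eps^{1/3}$, converges to the invariant measure of a pair of inviscid stochastic Burgers equations. Moreover, solutions driven by the same noise synchronize to leading order. This holds for every $\gamma>1$, uniformly over entropy solutions with arbitrarily large data and vacuum.

\tableofcontents

\section{Introduction}
This paper concerns the long time behaviour of a hyperbolic \emph{system} of conservation laws with multiplicative noise. Randomly forced scalar laws are studied largely as models of a stirred compressible fluid, and we ask whether the fluid really has the statistics of the model. Let $(\Omega,\mathcal F,\PP,\{\mathcal F_t\})$ be a stochastic basis satisfying the usual conditions, and let $W=(\beta_k)_{k\ge1}$ be a sequence of independent Brownian motions on it. On $\T=\R/\mathbb Z$ we consider
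\begin{equation}\label{euler}
d\rho+\partial_x m\,dt=0,\qquad
dm+\partial_x(\rho u^2+\kappa\rho^\gamma)\,dt=\sqrt\eps\,\rho\sum_{k\ge1}g_k\,d\beta_k .
\end{equation}
Here $\rho\ge0$ is the density, $m=\rho u$ is the momentum, $\gamma>1$, $\theta=(\gamma-1)/2$ and $\kappa=\theta^2/\gamma$. The coefficients $g_k$ may depend on the solution. The total mass is $1$ and the total momentum is $0$. This covers a gas in a closed tube, and a homogeneously stirred periodic gas seen from its centre of mass.

For $\eps=0$, entropy solutions with large data and vacuum were constructed by compensated compactness, see DiPerna \cite{Di}, Lions, Perthame and Tadmor \cite{LPT}, and Lions, Perthame and Souganidis \cite{LPS}. No uniqueness theorem is available in this class. Periodic solutions of small oscillation decay like $1/t$ by the work of Glimm and Lax \cite{GL}. Chen and Frid \cite{CF} proved decay of large bounded periodic solutions without a rate; see also \cite{Ts}. The description of small waves by Burgers equations was justified for weak solutions of small total variation by DiPerna and Majda \cite{DM}, and developed further in \cite{Sc,CXZ}.

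For scalar equations with noise, E, Khanin, Mazel and Sinai \cite{EKMS} constructed the unique invariant measure of the inviscid Burgers equation. Its turbulent scaling laws are established in the book of Boritchev and Kuksin \cite{BK}. Debussche and Vovelle \cite{DV} treated non-degenerate fluxes with additive noise on the torus. Dong, Zhang and Zhang \cite{DZZ}, whose work is our starting point, treated multiplicative noise in a bounded domain and obtained mixing in the Wasserstein distance, uniformly in the initial state. A survey is given in \cite{CP}. The uniqueness proofs rest on the $L^1$ contraction or on a variational formula, and (\ref{euler}) has neither.

Berthelin and Vovelle \cite{BV} constructed martingale entropy solutions of (\ref{euler}). They asked whether an equilibrium in law is reached, and which one. Long time results have since been obtained after adding friction \cite{KTT,DKT}. Without friction, weak one-dimensional turbulence has long been expected to consist of two families of Burgers waves, see Tatsumi and Tokunaga \cite{TT}. We know of no published proof of this picture for the stationary regime.

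Our purpose is to prove it. We show that, as $\eps\to0$ and $\eps^{1/3}t\to\infty$,
\[
\text{the law of }\ \eps^{-1/3}\big(m+\theta(\rho-1),\ m-\theta(\rho-1)\big)(t)\ \text{ converges to }\mu ,
\]
where $\mu$ is the invariant measure of a pair of stochastic Burgers equations (Theorem \ref{main}). The convergence is uniform over all entropy solutions, and no upper bound is placed on $t$. Two solutions driven by the same noise agree up to $o(\eps^{1/3})$. Thus neither the initial state nor a possible non-uniqueness of solutions affects the leading order. The mean energy, the dissipation constant and the spectrum converge as well. The result is asymptotic: we do not prove uniqueness of a stationary law at fixed $\eps$, and we obtain no rate.

The main difficulty is that the solutions are small only in energy. They have no small $L^\infty$ or $BV$ bound, and the energy controls only the quadratic entropy of the limit equation. By a theorem of Panov \cite{Pa}, in the form given by De Lellis, Otto and Westdickenberg \cite{DOW}, one entropy suffices for solutions in $L^4$. We prove exactly this critical $L^4$ bound. The tool is the interaction identity underlying the div--curl lemma of Murat and Tartar, used quantitatively as in Golse and Perthame \cite{GP}. A Fourier argument in the kinetic variable shows that states far from equilibrium, other than the vacuum, do not contribute at the quartic order. The entropies are chosen so that the vacuum contributes with a good sign. To reach all times we also need an a priori energy bound. At small energy it follows from the Burgers limit itself, in the spirit of Giacomelli and Otto \cite{GO}. At larger energy it follows from rigidity arguments.

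Section 2 contains the hypotheses, the notion of solution and the basic estimates. The results are stated in Section 3. The Burgers approximation is proved in Section 4, the energy bound in Section 5, and the ergodic theorem in Section 6. Constants $C$ may vary from line to line. They never depend on $\eps$ or on the solution.

\section{Preliminaries}
We write $\ov f=\int_\T f\,dx$, and $\|\cdot\|_p$ for the norm of $L^p(\T)$. Let $K$ be the odd periodic function with $K'=\delta_0-1$. Then $|K|\le\frac12$ and $\partial_xK*f=f-\ov f$.

States $U=(\rho,m)$ belong to $\mathcal S=\{\rho>0\}\cup\{(0,0)\}$, with $u=0$ in the vacuum. The rest state is $U_*=(1,0)$. We put
\begin{gather*}
c=\rho^\theta,\qquad R=|u|+c,\qquad w_\pm=u\pm(c-1),\qquad \ell_\pm=m\pm\theta(\rho-1),\\
e(U)=\tfrac12\rho u^2+\tfrac{\kappa}{\gamma-1}\big(\rho^\gamma-1-\gamma(\rho-1)\big),\qquad
\alpha=\tfrac{1+\theta}2=\tfrac{\gamma+1}4,\qquad \alpha'=\tfrac{1-\theta}2 .
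\end{gather*}
Let $w=(w_+,w_-)$, $\partial_\pm=\partial/\partial w_\pm$ and $\cN=\{|w|\le\frac12\}$. On $\cN$ we have $\ell_\pm=w_\pm+O(|w|^2)$, $e=\frac14|w|^2+O(|w|^3)$ and $e\asymp|w|^2$. Outside $\cN$ we have $e\asymp1+\rho R^2$.

For sequences of random variables, $O_P$ and $o_P$ denote boundedness and smallness in probability. Given countably many such relations and $\delta>0$, there are events of probability at least $1-\delta$ on which they all hold uniformly, as ordinary $O$ and $o$ relations. We may therefore \emph{argue pathwise}: we fix one sample point for each $n$ so that the given relations hold, and any $O$ or $o$ relation deduced for all such choices holds in probability.

\subsection{Hypotheses}
We fix $\gamma>1$, a constant $C_0$ and a profile $h=(h_k)_{k\ge1}$. The norm of $\ell^2$ is denoted by $|\cdot|$.
\begin{description}
\item[(H1)] $\ov{h_k}=0$ for all $k$, and $0<\sum_k\|h_k\|^2_{H^3(\T)}<\infty$.
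\item[(H2)] $g=(g_k)$ is a predictable $\ell^2$-valued random field with
\[
|g|\le C_0,\qquad |g-h|\le C_0\big(|\rho-1|+|u|+\|\rho-1\|_1\big).
\]
\item[(H3)] $\ov\rho=1$ and $\ov m=0$ at all times.
\end{description}
No non-degeneracy is assumed beyond $h\ne0$. A single Brownian motion is allowed.

\subsection{Entropy solution}
We use the entropies of the kinetic formulation \cite{LPT}. Let $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. Let $Z,Z'$ be independent auxiliary variables with density $c_\lambda(1-z^2)^\lambda$ on $(-1,1)$, and let $\mathsf E$ denote their expectation. Put $\chi_U(\xi)=c_\lambda(c^2-(\xi-u)^2)^\lambda$ on $I_U=(u-c,u+c)$ and $\chi_U=0$ elsewhere. Define
\begin{align*}
\eta^\psi&=\int\psi\chi_U\,d\xi=\rho\,\mathsf E\psi(u+cZ),\\
q^\psi&=\rho\,\mathsf E\big[(u+\theta cZ)\psi(u+cZ)\big]=\theta\eta^{\xi\psi}+(1-\theta)u\eta^\psi .
\end{align*}
Then
\begin{equation}\label{riem}
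\partial_\pm q^\psi=(u\pm\theta c)\,\partial_\pm\eta^\psi,\qquad \eta^{\psi'}=(\partial_++\partial_-)\eta^\psi .
\end{equation}
By cross-differentiation, $\partial_+\partial_-\eta^\psi(U_*)=0$ whenever $\nabla\eta^\psi(U_*)=0$. Let $\mathcal P$ be the set of $\psi\in C^2(\R)$ such that $\psi''$ has polynomial growth.

\begin{dfn}[Entropy solution]\label{def}
An entropy solution on $[0,T]$ consists of a stochastic basis, a Wiener process $W$ and predictable fields $U,g$ satisfying (H2)--(H3), such that:
\begin{enumerate}
\item $U\in C([0,T];H^{-2}(\T))$ a.s., and $\E\int_0^T\ov{\rho R^k}\,dt<\infty$ for every $k\geq 0$;
\item for every convex $\psi\in\mathcal P$ there is a random measure $\fm^\psi\ge0$ such that, a.s.\ in $\mathcal D'((0,T)\times\T)$,
\begin{equation}\label{ent}
d\eta^\psi+\partial_xq^\psi\,dt=\sqrt\eps\,\eta^{\psi'}g\cdot dW+\tfrac\eps2|g|^2\eta^{\psi''}dt-\fm^\psi .
\end{equation}
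\end{enumerate}
\end{dfn}

The choices $\psi=\pm1,\pm\xi$ give (\ref{euler}). By linearity (\ref{ent}) holds for all $\psi\in\mathcal P$, and $|\fm^\psi|\le\fm^\phi$ if $|\psi''|\le\phi''$. Equivalently, $\fm^\psi=\int\psi''(\xi)\,\fm(\cdot,d\xi)$ for a nonnegative kinetic measure $\fm$. The finiteness of the moments in item 1 is used only qualitatively.

\begin{remark}\label{examples}
For bounded initial data and bounded continuous $g=g(x,\rho,u)$, solutions of (\ref{euler}) are obtained in \cite{BV} as limits in law of pathwise unique parabolic approximations. The approximations satisfy the entropy balance and uniform moment bounds of every order, so the limits have properties 1 and 2. Hypothesis (H3) is met in the following two settings.

(a) \emph{Closed tube.} A flow in $(0,\frac12)$ with $m=0$ on the boundary is identified with a periodic flow with $\rho$ even and $m$ odd. Let $g$ be Lipschitz in $(\rho,u)$, with $g(-x,\rho,-u)=-g(x,\rho,u)$, and let $h=g(\cdot,1,0)$. If the data and coefficients are approximated symmetrically, uniqueness makes the approximations symmetric. Their limit is then symmetric too.

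(b) \emph{Homogeneous stirring.} Let $g=h=(b_j\cos2\pi jx,\,b_j\sin2\pi jx)_{j\ge1}$. Put $P=\ov m$ and $X=\int_0^tP\,dr$, and replace $(\rho,u)$ by $(\rho,u-P)(t,\cdot+X)$. Test (\ref{ent}), for $\psi=e^{il\xi}$, against $e^{2\pi ijx}$ and multiply by $e^{-i(2\pi jX+lP)}$. It\^o's product rule shows that the new fields satisfy (\ref{ent}), with the translated kinetic measure and with coefficients $h(\cdot+X)-\ov{\rho h}$. We then rotate the $j$-th pair of Brownian motions through the angle $2\pi jX$. In terms of the new density the coefficients become $h-\ov{\rho h}$, so (H2)--(H3) hold.
\end{remark}

By (\ref{ent}), the integral of $\eta^\psi$ against a smooth function of $x$ has a c\`adl\`ag version on $(0,T)$, which is a semimartingale. We always use this version. In particular we set
\[
M_k=\ov{\eta^{|\xi|^k}}\asymp\ov{\rho R^k},\qquad \cE=\tfrac12M_2-\tfrac\kappa{\gamma-1},\qquad D(s,t)=\fm^{\xi^2/2}((s,t]\times\T).
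\]
By convexity $\ov{e(U(t))}\le\cE(t)$ for all $t$, with equality for a.e.\ $t$. Also $\|\rho-1\|_1+\|m\|_1\le C\cE^{1/2}$. The energy balance is
\begin{equation}\label{bal}
\cE(t)=\cE(s)-D(s,t)+N(s,t),\qquad N(s,t)=\frac\eps2\int_s^t\ov{\rho|g|^2}\,dr+\sqrt\eps\int_s^t\ov{mg}\cdot dW .
\end{equation}
Since $|\ov{mg}|^2\le C\cE$, the Burkholder--Davis--Gundy (BDG) inequality and absorption give, for $1\le p<\infty$,
\begin{equation}\label{noise}
\Big\|\sup_{s\le t\le s+r}|N(s,t)|\Big\|_{L^p(\Omega)}\le C_p\Big(\big(\eps r\|\cE(s)\|_{L^p(\Omega)}\big)^{1/2}+\eps r\Big).
\end{equation}
All moments of $\cE(s)$ are finite for a.e.\ $s$, and hence for all $s>0$.

\subsection{Interaction estimates}
Set $\Gamma(\psi_1,\psi_2)=\eta^{\psi_1}q^{\psi_2}-\eta^{\psi_2}q^{\psi_1}=\theta(\eta^{\psi_1}\eta^{\xi\psi_2}-\eta^{\psi_2}\eta^{\xi\psi_1})$. With $\xi=u+cZ$ and $\zeta=u+cZ'$, symmetrization gives
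\begin{equation}\label{Gam}
\Gamma(\psi_1,\psi_2)=\frac\theta2\,\rho^{\gamma+1}\,\mathsf E\Big[(Z-Z')^2\,\frac{\psi_1(\zeta)\psi_2(\xi)-\psi_1(\xi)\psi_2(\zeta)}{\xi-\zeta}\Big].
\end{equation}
Define
\[
\cI(\psi_1,\psi_2)=\ov{\Gamma(\psi_1,\psi_2)}-\ov{\eta^{\psi_1}}\;\ov{q^{\psi_2}}+\ov{\eta^{\psi_2}}\;\ov{q^{\psi_1}} .
\]
This quantity is unchanged if constants are added to the entropies or to the fluxes.

\begin{lemma}\label{inter}
Let $\psi_1,\psi_2\in\mathcal P$, $a_i=\|\eta^{\psi_i'}\|_1$ and $b_i=\|\eta^{\psi_i''}\|_1$. Let $n_i$ be c\`adl\`ag processes without upward jumps such that $\inf_{a\in\R}\|\eta^{\psi_i}-a\|_1\le n_i$ for a.e.\ $t$. There is a continuous martingale $Y$ with $d[Y]\le C\eps(n_1a_2+n_2a_1)^2dt$ such that, for $0<s<t<T$,
\begin{align*}
\Big|\int_s^t\cI(\psi_1,\psi_2)\,dr+Y_t-Y_s\Big|\le{}& n_1n_2(s)+n_1n_2(t)+C\eps\int_s^t(n_1b_2+n_2b_1+a_1a_2)\,dr\\
&+\int_{(s,t]\times\T}\big(n_1(r-)\,d|\fm^{\psi_2}|+n_2(r-)\,d|\fm^{\psi_1}|\big).
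\end{align*}
\end{lemma}
\begin{proof}
Let $K_J$ be the Fej\'er means of $K$. The process $\int_\T(K_J*\eta^{\psi_1})\eta^{\psi_2}dx$ is a finite sum of products of semimartingales, and it is bounded by $n_1n_2$. Apply the product rule and (\ref{ent}).

The flux terms converge to $\int\cI\,dr$ as $J\to\infty$, because entropies and fluxes belong to $L^2(\Omega\times(0,T)\times\T)$. The stochastic integrals converge in $L^2(\Omega)$ to the martingale
\[
Y=\sqrt\eps\int\ov{\big((K*\eta^{\psi_1})\eta^{\psi_2'}-(K*\eta^{\psi_2})\eta^{\psi_1'}\big)g}\cdot dW .
\]
The quadratic covariation is bounded by $C\eps a_1a_2\,dr$. The remaining terms, including the jumps, are estimated by $|K_J*\eta^{\psi_i}(r\pm)|\le n_i(r-)$.
\end{proof}

\begin{lemma}\label{mom}
Let $k=1$, or let $k\ge5$ be odd. Suppose that $\eps\le A^3$ and $\E M_2^{(k+1)/2}\le A^{k+1}$ on $[s,t]$. Then, for $s+1/A\le s'\le t$,
\[
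\E M_k(s')\le C_kA^k,\qquad \E\int_{s'}^t\ov{\rho^{\gamma+1}R^{k-1}}\,dr\le C_k\big(A^k+A^{k+1}(t-s')\big).
\]
\end{lemma}
\begin{proof}
For $k=1$, use $M_1\le M_2^{1/2}$ and apply Lemma \ref{inter} to $\cI(1,\xi)=\kappa\ov{\rho^{\gamma+1}}-\ov{\rho u^2+\kappa\rho^\gamma}$, with $n_1=1$ and $n_2=M_2^{1/2}$.

Let $k\ge5$. By (\ref{Gam}), both $\Gamma(1,\xi^k)$ and $\Gamma(\xi^2,\xi^{k-2})$ equal $\rho^{\gamma+1}$ times a positive definite form of degree $k-1$ in $(u,c)$. Next, $q^{\xi^k}\ge\min(1,\theta)\eta^{\xi^{k+1}}$, since $u\,\mathsf E(u+cZ)^k$ and $\mathsf E[Z(u+cZ)^k]$ are nonnegative. The $M_j$ are the absolute moments of a probability measure. Hence $M_iM_j\le M_{i+j}$ and
\[
M_3M_{k-2}\le M_2M_{k-1}\le M_2M_{k+1}^{(k-1)/(k+1)} .
\]
By (H3) and Young's inequality, we obtain for a large constant $C_1$
\[
C_1\cI(\xi^2,\xi^{k-2})-\cI(1,\xi^k)\ge\ov{\rho^{\gamma+1}R^{k-1}}+C^{-1}M_{k+1}-CM_2^{(k+1)/2}.
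\]
Apply Lemma \ref{inter} with $(n_1,n_2)=(M_2,M_{k-2})$ and with $(n_1,n_2)=(1,M_k)$. The terms containing $\fm$ are controlled by the balances of $M_2M_{k-2}$ and of $M_k$. Indeed, a downward jump of $M_j$ is at most $M_j(r-)$, so the dissipative part of $d(M_2M_{k-2})$ is at most $-\frac12\int_\T\big(M_2(r-)\,d\fm^{|\xi|^{k-2}}+M_{k-2}(r-)\,d\fm^{\xi^2}\big)$. All It\^o terms are bounded by $C\eps M_{k-2}$, which is absorbed by Young's inequality. For $y=\E M_k$ and $s\le s_1<s_2\le t$ we get
\begin{equation}\label{ode}
y(s_2)+\int_{s_1}^{s_2}\Big(y^{1+1/k}+\E\,\ov{\rho^{\gamma+1}R^{k-1}}\Big)dr\le Cy(s_1)+CA^{k+1}(s_2-s_1).
\end{equation}
On $[s'-1/A,s']$ the function $\tilde y(r)=\int_r^{s'}y^{1+1/k}$ satisfies $\tilde y\le Cy+CA^k$. Thus $-\tilde y'\ge(\tilde y/2C)^{1+1/k}$ as long as $\tilde y\ge2CA^k$. It follows that $\tilde y\le C'A^k$ at the midpoint of this interval. So $y\le C''A^k$ somewhere in its second half, and (\ref{ode}) gives both assertions.
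\end{proof}

The next lemma is the known reduction theorem for Tartar's relation \cite{Di,LPT,LPS,LW,CPe}. We include a short proof, because its argument is needed again in Section 4.

\begin{lemma}\label{red}
Let $\nu$ be a probability measure on $\mathcal S$ with $\nu(\rho R^k)<\infty$ for all $k\ge0$. If
\[
\nu(\Gamma(\psi_1,\psi_2))=\nu(\eta^{\psi_1})\nu(q^{\psi_2})-\nu(\eta^{\psi_2})\nu(q^{\psi_1})\qquad\text{for all }\psi_1,\psi_2\in C_c^\infty(\R),
\]
then $\nu$ is a Dirac mass.
\end{lemma}
\begin{proof}
The relation extends to bounded complex Borel functions with compact support. The function $F=\int\chi_U\,d\nu$ is integrable and lower semicontinuous. Hence $O=\{F>0\}$ is open and $1/F$ is locally bounded on $O$. For real $\phi\in C_c^\infty(O)$ and $k\in\R$, put $\phi_k=e^{ik\xi}\phi/F$. Then
\begin{equation}\label{fourier}
\frac d{dk}\,\nu\big(|\eta^{\phi_k}|^2\big)=\frac i\theta\,\nu\big(\Gamma(\phi_{-k},\phi_k)\big).
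\end{equation}
The right side decreases faster than any power of $|k|$, because $\nu(\eta^{\phi_k})=\int e^{ik\xi}\phi\,d\xi$ and $\nu(q^{\phi_k})$ is bounded. By the Riemann--Lebesgue lemma $\nu(|\eta^{\phi_k}|^2)\to0$ as $|k|\to\infty$. So this function is rapidly decreasing too.

By Fubini's theorem, for $\nu$-a.e.\ $U$ the quotient $\chi_U/F$ agrees a.e.\ on $O$ with a smooth function $r$. Suppose an endpoint of $I_U$ lies in $O$. Then $r$ vanishes on one side of it, and hence to infinite order. So $F=\chi_U/r$ is not integrable on the other side, which is impossible. On the other hand $I_U\subset O$ for $U\in\operatorname{supp}\nu$. Therefore $I_U$ is a component of $O$ for $\nu$-a.e.\ non-vacuum $U$.

Unless $\nu$ is concentrated on the vacuum, it thus has an atom $U$ with $\rho>0$, of some weight $a>0$. The choice $\psi_1=1_{I_U}$, $\psi_2=\xi1_{I_U}$ gives $a=a^2$.
\end{proof}

\subsection{The stochastic Burgers equation}
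Let $\mathcal C_L$ be the space of $B\in C([0,L];C^2(\T))$ with $B(0)=0$ and $\ov B=0$. For $\Phi_0\in C(\T)$, the problem
\begin{equation}\label{HJ}
\partial_\tau\Phi+\tfrac\alpha2(\partial_y\Phi+B)^2=0,\qquad\Phi(0)=\Phi_0,
\end{equation}
has a unique continuous viscosity solution, given by the Lax--Oleinik formula. The function $S_\tau(\Phi_0,B)=\partial_y\Phi(\tau)+B(\tau)$ is the entropy solution of
\begin{equation}\label{burg}
dz+\partial_y(\tfrac\alpha2z^2)\,d\tau=dB .
\end{equation}
We recall the following standard facts, see \cite{EKMS,BK}.
\begin{description}
\item[(B1)] The solutions form a flow, which is a contraction in $L^1$.
\item[(B2)] For $\tau\ge\tau_0>0$ we have $\partial_yS_\tau\le C$, where $C$ depends on $\tau_0$, on $L$ and polynomially on $\|B\|_{\mathcal C_L}$, but not on $\Phi_0$. Moreover $|S_\tau(\Phi_0,0)|\le1/(\alpha\tau)$.
\item[(B3)] For $\tau>0$, $S_\tau(\Phi_0,B)\in L^2$ is continuous in $(\tau,\Phi_0,B)$. The continuity in $B$ is uniform in $\Phi_0$.
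\end{description}
Property (B3) follows by interpolating between (B2) and the stability of the Lax--Oleinik formula in the uniform norm. It implies that
\[
\Delta_L(B)=\sup_{\Phi_0}\|S_L(\Phi_0,B)-S_L(0,B)\|_2
\]
is continuous on $\mathcal C_L$.

Let $(\mathsf W_k)$ be independent white noises on $\R\times\T$. The limiting forces are
\begin{equation}\label{Bpm}
B_\pm(\tau,y)=\sum_k\int_0^\tau\!\!\int_\T h_k(y\pm a)\,\mathsf W_k(dr,da),\qquad\tau\in\R .
\end{equation}
Put $B_\pm^{(L)}=B_\pm(\cdot-L)-B_\pm(-L)\in\mathcal C_L$. The following is the one force, one solution principle of \cite{EKMS}.

\begin{lemma}\label{1f1s}
Almost surely, as $L\to\infty$, $\Delta_L(B^{(L)}_\pm)\to0$ and $S_L(0,B_\pm^{(L)})$ converges in $L^2$ to a limit $z_\pm^*$.
\end{lemma}
\begin{proof}
The set of states reachable at time $0$ from time $-L$ decreases with $L$. It is bounded in $L^\infty$ by (B2). A centred Gaussian measure charges every ball around $0$. By independence, the past therefore contains intervals of any given length on which the increments of $B_\pm$ are arbitrarily small. At the end of such an interval all solutions are close to $0$, by (B2)--(B3). By (B1) they remain close to each other in $L^1$ afterwards.
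\end{proof}

We denote by $\mu$ the law of $(z_+^*,z_-^*)$. It is the unique invariant measure, on mean-zero functions, of the pair of equations (\ref{burg}) driven by $B_\pm$. Both marginals equal the same translation invariant measure $\mu_0$. Scaling out $\alpha$ from (\ref{burg}) gives
\[
\tfrac12\int\|z\|_2^2\,\mu_0(dz)=\alpha^{-2/3}C_h ,
\]
where $C_h\in(0,\infty)$ depends only on $h$.

\section{Statement of main results}
We assume (H1)--(H3) throughout. The results of this section are proved in Sections 4, 5 and 6.

\subsection{The Burgers approximation}
Fix $L>0$. Let $V_n\to0$, $0\le\eps_n\le V_n^3$, $s_n>1$ and $t_n=s_n+L/V_n$. Let $U_n$ be entropy solutions with noise strength $\eps_n$, defined beyond time $t_n$, such that
\begin{equation}\label{small}
\sup_nV_n^{-2}\|\cE_n(s_n-1)\|_{L^p(\Omega)}<\infty\qquad\text{for all }p<\infty .
\end{equation}
In the frames moving with the sound speeds $\pm\theta$, the forces and the initial potentials are
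\begin{align*}
B^n_\pm(\tau,y)&=\frac{\sqrt{\eps_n}}{V_n}\int_{s_n}^{s_n+\tau/V_n}h\big(y\pm\theta(r-t_n)\big)\cdot dW(r),\\
\Phi^n_\pm(y)&=V_n^{-1}\big(K*\ell_\pm(U_n(s_n))\big)(y\mp\theta L/V_n).
\end{align*}

\begin{thm}\label{approx}
Let $z^n_\pm=S_L(\Phi^n_\pm,B^n_\pm)$. Then, in probability,
\[
\sum_\pm\big\|V_n^{-1}\ell_\pm(U_n(t_n))-z_\pm^n\big\|_1+\Big|V_n^{-2}\cE_n(t_n)-\tfrac14\sum_\pm\|z^n_\pm\|_2^2\Big|\longrightarrow0 .
\]
\end{thm}

\subsection{The a priori energy bound}
The next estimate shows that (\ref{small}) eventually holds with $V=\eps^{1/3}$, whatever the initial state.

\begin{prp}\label{energy}
For $1\le p<\infty$ there is $C=C(p,\gamma,C_0,h)$ such that every entropy solution satisfies
\[
\|\cE(t)\|_{L^p(\Omega)}\le C\big(t^{-2}+\eps^{2/3}\big),\qquad0<t<T .
\]
\end{prp}

\subsection{Ergodicity in the weak noise limit}
Let $\mathfrak S(\eps,t)$ be the class of all entropy solutions with noise strength $\eps$ defined beyond time $t$. Let $\mathcal D_\eps(U(t))$ be the law of $\eps^{-1/3}(\ell_+,\ell_-)(U(t))$ on $L^1(\T)^2$. Let $\mathcal W_p$ be the Wasserstein distance of order $p$ on this space. Our main result is the following.

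\begin{thm}\label{main}
Let $\gamma>1$ and $1\le p<\infty$. As $\eps\to0$ and $\eps^{1/3}t\to\infty$, the following hold.
\begin{description}
\item[(i)] (Mixing) $\displaystyle\sup_{U\in\mathfrak S(\eps,t)}\mathcal W_p\big(\mathcal D_\eps(U(t)),\mu\big)\to0$.
\item[(ii)] (Synchronization) $\sup\,\eps^{-p/3}\,\E\|U(t)-\tilde U(t)\|_1^p\to0$. The supremum is over all $U,\tilde U\in\mathfrak S(\eps,t)$ with the same stochastic basis and the same $W$.
\item[(iii)] (Energy) $\displaystyle\sup_{U\in\mathfrak S(\eps,t)}\Big|\eps^{-2/3}\,\E\cE(t)-\Big(\frac4{\gamma+1}\Big)^{2/3}C_h\Big|\to0$.
\end{description}
\end{thm}

In particular, the rescaled laws of any family of stationary solutions converge to $\mu$. The time scale $\eps^{-1/3}$ cannot be shortened, since a gas starting from rest has $\E\cE(t)\le C\eps t$.

In setting (b) of Remark \ref{examples}, $B_+$ and $B_-$ are uncorrelated. Hence $\mu=\mu_0\otimes\mu_0$: the two wave families become independent, although the same force drives both. In setting (a) we have $z_-^*(y)=-z_+^*(-y)$. There the limit is homogeneous Burgers turbulence folded onto the tube, even if the force is localized in space.

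\begin{cor}\label{kolm}
In the same limit, uniformly over $\mathfrak S(\eps,t)$, the ratio of the dissipation rate to the energy to the power $3/2$ converges:
\[
\frac{\frac2t\,\E D(t/2,t)}{(\E\cE(t))^{3/2}}\longrightarrow\frac{\gamma+1}{8\,C_h^{3/2}}\sum_k\|h_k\|_2^2 .
\]
Moreover, each Fourier coefficient satisfies $\eps^{-2/3}\,\E|\widehat m(t,j)|^2\to\frac12\int|\widehat z(j)|^2\mu_0(dz)$.
\end{cor}

The limiting spectrum is thus that of Burgers turbulence. For smooth $h$ its layer averages are of order $j^{-2}$, see \cite{BK}.

\section{Proof of the Burgers approximation}
We mostly omit the index $n$. In this section $\av f$ is the average of $f(U)$ over $(s_n,t_n)\times\T$. By (\ref{small}), (\ref{bal}), (\ref{noise}) and Lemma \ref{mom},
\begin{equation}\label{basic}
\sup_{[s_n,t_n]}\cE+D(s_n,t_n)=O_P(V^2),\qquad\av{\rho R^k}=O_P(1)\quad\text{for all }k\geq0 .
\end{equation}

Put $\hat\eta^\psi=\eta^\psi-\eta^\psi(U_*)$ and $\hat q^\psi=q^\psi-q^\psi(U_*)$, and let $\hat\Gamma$ be $\Gamma$ formed with these normalized pairs. Let $\cA$ be the set of smooth $\psi$ such that $\psi''$ has compact support. Let $\cQ=\{\psi\in\cA:\nabla\eta^\psi(U_*)=0\}$. For $\psi\in\cQ$ we have
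\[
|\hat\eta^\psi|+|\hat q^\psi|\le Ce,\qquad|\eta^{\psi'}|\le C(e^{1/2}+e).
\]
For $\psi\in\cA$, the functions $\hat\eta^\psi,\hat q^\psi$ are linear in $(\rho-1,m)$ up to $O(e)$. So their spatial means are $O(\cE)$.

A function $f$ on $\mathcal S$ is called \emph{negligible} if $|f|\le C|w|^5$ on $\cN$ and $|f|\le C(\rho+\rho R+\rho^{\gamma+1})$ outside $\cN$. We first construct entropies adapted to the $+$ family. The $-$ family is obtained by the reflection $(x,u)\mapsto(-x,-u)$. Write $\jmath(\psi)=(\partial_+^2\eta^\psi,\partial_-^2\eta^\psi,\partial_-^3\eta^\psi)(U_*)$.

\begin{lemma}\label{special}
There are $\Psi_1\in\cA$ and $\Psi_2\in\cQ$ such that $\eta_i=\hat\eta^{\Psi_i}$ and $J_i=\hat q^{\Psi_i}-\theta\eta_i$ have the following properties.
\begin{description}
\item[(a)] We have $|\eta_1-\ell_+|\le Ce$. On $\cN$,
\begin{gather*}
\eta_2=w_+^2+O(|w|^3),\qquad J_1=\tfrac\alpha2w_+^2+\alpha'w_+w_-+O(|w|^3),\\
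J_2=\tfrac{2\alpha}3w_+^3+\alpha'w_+^2w_-+O(|w|^4).
\end{gather*}
\item[(b)] The function $H=\eta_1J_2-\eta_2J_1=\hat\Gamma(\Psi_1,\Psi_2)$ differs from $\frac\alpha6w_+^41_\cN+\theta1_{\cN^c}$ by a negligible function.
\item[(c)] There are convex $\varphi_k\in\cQ$, $k\in\mathbb N$, with $\jmath(\varphi_k)\to\jmath(\Psi_2)=(2,0,0)$.
\end{description}
\end{lemma}
\begin{proof}
We claim that the eight functionals $\eta^\psi(U_*)$, $q^\psi(U_*)$ and $\partial_\pm^j\eta^\psi(U_*)$, $j=1,2,3$, are linearly independent on $C_c^\infty(\R)$. We have $\chi_U=c_\lambda(1+w_+-\xi)_+^\lambda(1-w_-+\xi)_+^\lambda$. Near $\xi=1$, the distribution $\partial_+^j\chi_{U_*}$ is $c_\lambda(1+\xi)^\lambda$ times a nonzero homogeneous distribution of degree $\lambda-j$. The other five are smooth multiples of $(1-\xi)_+^\lambda$ there. By scaling at $\xi=1$, the $\partial_+^j$ cannot occur in a linear relation. The same argument at $\xi=-1$ excludes the $\partial_-^j$. Finally $\chi_{U_*}$ and $\theta\xi\chi_{U_*}$ are independent. Hence the eight values can be prescribed freely.

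Take $\Psi_1=\xi+\theta+\psi$, where $\psi\in C_c^\infty$ is chosen so that $\eta^\psi$, $q^\psi$, $\nabla\eta^\psi$ and $\partial_-^2\eta^{\Psi_1}$ vanish at $U_*$. Take $\Psi_2\in C_c^\infty\cap\cQ$ with $\eta^{\Psi_2}(U_*)=0$, $q^{\Psi_2}(U_*)=1$ and $\jmath(\Psi_2)=(2,0,0)$. On the line $w_+=0$ we have $\eta_i=O(|w_-|^{i+2})$, so $J_i=O(|w_-|^{i+2})$ there by (\ref{riem}). Also $\partial_+J_i=(\alpha w_++\alpha'w_-)\partial_+\eta_i$. Integration in $w_+$ gives (a).

Part (a) gives (b) on $\cN$. Outside $\cN$ we use
\[
H=\theta+\Gamma(\Psi_1,\Psi_2)-\eta^{\Psi_1}-\theta q^{\Psi_2}+\kappa\eta^{\Psi_2}.
\]
The quotient in (\ref{Gam}) is bounded for the pair $(\Psi_1,\Psi_2)$, so $|\Gamma|\le C\rho^{\gamma+1}$. This proves (b).

For (c) we use Lax's entropies. We have $\eta^{e^{k\xi}}=e^{kw_+}G_k(w_+-w_-)$, where $G_k(r)$ is a constant multiple of
\[
(2+r)^{2\lambda+1}\int_0^1e^{-ks(2+r)}\big(s(1-s)\big)^\lambda ds .
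\]
Thus $|G_k^{(j)}(0)|\le C_jG_k(0)$ uniformly in $k\ge1$. Modify $2e^{k\xi}/(k^2G_k(0))$ outside $[-2,2]$ to a convex element of $\cA$. Then subtract the affine function that cancels the gradient of its entropy at $U_*$. This affine function has coefficients $O(1/k)$, so the result $\varphi_k$ satisfies $\jmath(\varphi_k)=(2,0,0)+O(1/k)$.
\end{proof}

The following critical bound is the key estimate. Put
\[
\Theta=|w|^41_\cN+(1+\rho R^2+\rho^{\gamma+1})1_{\cN^c}.
\]

\begin{lemma}\label{quartic}
We have $\av\Theta=O_P(V^4)$. If $f$ is negligible, then $\av{|f|}=o_P(V^4)$.
\end{lemma}
\begin{proof}
Let $\Lambda=\av\Theta+V^4$. Apply Lemma \ref{inter} with $n_i=C\cE$ if $\psi_i\in\cQ$, and with $n_i=C(\cE^{1/2}+\cE)$ if $\psi_i\in\cA$. Correspondingly $a_i=O_P(V)$ or $a_i\le C$, and always $b_i\le C$. The time interval has length $L/V$, and $\eps L/V\le LV^2$. By (\ref{basic}), the time average of $\cI(\psi_1,\psi_2)$ is $O_P(V^4)$ on $\cA\times\cQ$ and $O_P(V^5)$ on $\cQ\times\cQ$. Therefore
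\begin{align}
\av{\hat\Gamma(\psi_1,\psi_2)}&=O_P(V^4)&&\text{if }\psi_1\in\cA,\ \psi_2\in\cQ,\label{G1}\\
\av{\hat\Gamma(\psi_1,\psi_2)}&=O_P(V)\,\Lambda&&\text{if }\psi_1,\psi_2\in\cQ\text{ and }\hat\eta^{\psi_2}=O(|w|^3)\text{ on }\cN.\label{G2}
\end{align}
For (\ref{G2}) we used $|\hat\eta^{\psi_2}|+|\hat q^{\psi_2}|\le C(e\Theta)^{1/2}$, which bounds the averaged products of means by $O_P(V^3)\Lambda^{1/2}$. We now argue pathwise.

\emph{Step 1: large states.} Let $\phi$ be smooth, even and nondecreasing on $\R_+$, with $\phi=0$ on $[0,2]$ and $\phi=1$ on $[3,\infty)$. If $R\ge4$ and, say, $u\ge0$, then $u+cZ\ge3$ whenever $Z\ge\frac34$. So (\ref{Gam}) gives $\Gamma(\phi,\xi\phi)\ge C^{-1}\rho^{\gamma+1}1_{R\ge4}$. By (\ref{G2}),
\begin{equation}\label{tail1}
\av{\rho^{\gamma+1}1_{R\ge4}}=o(\Lambda).
\end{equation}
Next let $\psi=\xi\phi(\xi/2)$. Then $\hat\Gamma(1,\psi)=\Gamma(1,\psi)-q^\psi$ and $|\Gamma(1,\psi)|\le C\rho^{\gamma+1}1_{R\ge4}$. Since $\psi$ is odd and nondecreasing, $q^\psi\ge0$. Since $\psi-\xi$ is bounded, $q^\psi\ge\rho u^2+\kappa\rho c^2-C\rho R$. Hence (\ref{G1}) and (\ref{tail1}) give, for some constant $R_0$,
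\begin{equation}\label{tail2}
\av{\rho R^21_{R\ge R_0}}=O(V^4)+o(\Lambda).
\end{equation}

\emph{Step 2: intermediate states.} The measures $f\mapsto\av f/\Lambda$ are locally bounded on $\{\rho>0\}\setminus\{U_*\}$. Let $\nu$ be a vague limit point, so that $\nu(\Theta)\le1$. We show that $\nu=0$.

Let $T_1,\dots,T_6$ be the functionals $\eta^\psi,q^\psi,\partial_\pm\eta^\psi,\partial_\pm^2\eta^\psi$ evaluated at $U_*$. Let $\cQ_0\subset C_c^\infty$ be their common kernel. For $\psi\in\cQ_0$, both $\eta^\psi$ and $q^\psi$ are $O(|w|^3)$, and hence so is $\eta^{\xi\psi}$. For $\psi_1,\psi_2\in\cQ_0$ we have $|\Gamma|\le C|w|^6$ on $\cN$ and $|\Gamma|\le C\rho^{\gamma+1}$ everywhere. By (\ref{tail1}), the complement of the compact set $\{\rho\ge\delta,\,|w|\ge\delta,\,R\le4\}$ contributes $O(\delta)+o(1)$ to $\av\Gamma/\Lambda$. So (\ref{G2}) yields
\begin{equation}\label{lin}
\nu(\Gamma(\psi_1,\psi_2))=0,\qquad\psi_1,\psi_2\in\cQ_0 .
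\end{equation}
This holds first on a countable dense set, and then in general by continuity and complex bilinearity.

Choose real $\vartheta_j\in C_c^\infty$ with $T_i\vartheta_j=\delta_{ij}$. For real $\phi\in C_c^\infty(\R\setminus\{\pm1\})$ put
\[
\phi_k=e^{ik\xi}\phi-\sum_jT_j(e^{ik\xi}\phi)\,\vartheta_j\in\cQ_0 .
\]
The distributions $T_j$ are smooth away from $\pm1$, so the coefficients in this sum are Schwartz functions of $k$. For $U$ near $U_*$, the function $\phi\chi_U$ is smooth in $(U,\xi)$. Elsewhere $\rho\le C\Theta^{1/2}$. Hence
\[
|\eta^{\phi_k}|+|\partial_k\eta^{\phi_k}|\le C\Theta^{1/2}\qquad\text{uniformly in }k.
\]
The remainder $r_k=\partial_k\phi_k-i\xi\phi_k$ is a combination of the $\vartheta_j$ and $\xi\vartheta_j$ with Schwartz coefficients, and $\eta^{r_k}=O(|w|^3)$. So $|\eta^{r_k}|\le C_l(1+|k|)^{-l}\Theta^{1/2}$ for every $l$.

Consequently (\ref{fourier}) holds up to a rapidly decreasing error, and its right side vanishes by (\ref{lin}). As in Lemma \ref{red}, $\nu(|\eta^{\phi_k}|^2)$ is rapidly decreasing. Thus $\phi\chi_U$ is smooth for $\nu$-a.e.\ $U$. Since $\phi$ is arbitrary, both endpoints of $I_U$ belong to $\{\pm1\}$. This means $U=U_*$, and so $\nu=0$.

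\emph{Step 3: conclusion.} By (\ref{tail1}) and Step 2, and since $\rho^{\gamma+1}\le\delta\Theta$ for $\rho\le\delta$ small,
\[
\av{|w|^51_\cN+\rho^{\gamma+1}1_{\cN^c}}=o(\Lambda).
\]
Outside $\cN$ we have $\rho+\rho R\le\delta\Theta+C_\delta\rho^{\gamma+1}$ for every $\delta>0$. So $\av{|f|}=o(\Lambda)$ for negligible $f$. Now apply (\ref{G1}) to $H$ and to its reflection. By Lemma \ref{special}(b),
\[
\av{|w|^41_\cN+1_{\cN^c}}=O(V^4)+o(\Lambda).
\]
Together with (\ref{tail1}) and (\ref{tail2}), this gives $\Lambda=O(V^4)+o(\Lambda)$. Both assertions follow.
\end{proof}

We need two deterministic lemmas on $Q=(0,L)\times\T$. The first is a div--curl lemma.

\begin{lemma}\label{divcurl}
Let $f_n,F_n,e_n,G_n\in L^2(Q)$ converge weakly in $L^1(Q)$ to $f\in L^4$, $F\in L^2$, $e\in L^2$ and $G\in L^{4/3}$. Assume that:
\begin{description}
\item[(a)] $\partial_\tau f_n+\partial_yF_n\to0$ in total variation, $\ov{f_n}\to0$ in $L^\infty$, and $K*f_n$ converges in $L^\infty$ to a continuous function;
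\item[(b)] $\partial_\tau e_n+\partial_yG_n$ is bounded in total variation, and $e_n$ is bounded in $L^\infty_\tau L^1_y$.
\end{description}
Then $f_nG_n-e_nF_n\to fG-eF$ in $\mathcal D'(Q)$.
\end{lemma}
\begin{proof}
Fix $\varphi\in C_c^\infty(Q)$. Let $(f^\delta,F^\delta)$ be a space-time mollification of $(f,F)$, and put $f'=f_n-f^\delta$, $F'=F_n-F^\delta$. Test $\partial_\tau e_n+\partial_yG_n$ with $\varphi\,K*f'$. For fixed $n$ this is justified by a further mollification. We obtain
\[
\Big|\int_Q\varphi\big[(f'-\ov{f'})G_n-e_n(F'-\ov{F'})\big]\Big|\le C_\varphi\big(\|K*f'\|_{L^\infty}+\|\partial_\tau f_n+\partial_yF_n\|_{TV}\big),
\]
with norms taken near $\operatorname{supp}\varphi$. The right side vanishes as $n\to\infty$ and then $\delta\to0$. The functions $\int\varphi e_n\,dy$ are bounded in $BV(0,L)$, so they converge boundedly and in measure. Hence the terms with $\ov{F'}$ and $\ov{f'}$ vanish in the same limit. Finally $\int\varphi(f^\delta G_n-e_nF^\delta)\to\int\varphi(fG-eF)$.
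\end{proof}

The second adapts the argument of \cite{DOW} to a force that is only continuous in time.

\begin{lemma}\label{single}
Let $B\in\mathcal C_L$, $\Phi\in C([0,L]\times\T)$ and $z=\partial_y\Phi+B\in L^4(Q)$. Suppose that, in $\mathcal D'(Q)$, $\partial_\tau\Phi+\frac\alpha2z^2=0$ and
\begin{equation}\label{one}
\partial_\tau(z-B)^2+\alpha\,\partial_y\big(\tfrac23z^3-Bz^2\big)\le C(1+z^2).
\end{equation}
Then $\Phi$ is the viscosity solution of (\ref{HJ}) with datum $\Phi(0)$.
\end{lemma}
\begin{proof}
Mollification and Jensen's inequality show that $\Phi$ is a subsolution. Suppose it is not a supersolution. Then there is a smooth $\zeta$ such that $\Upsilon=\Phi-\zeta$ has a strict local minimum $0$ at a point of $Q$, near which
\[
\varsigma:=-\partial_\tau\zeta-\tfrac\alpha2b^2\ge\varsigma_0>0,\qquad b:=B+\partial_y\zeta .
\]
Put $v=\partial_y\Upsilon=z-b$. The hypotheses give
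\[
\partial_\tau\Upsilon=\varsigma-\alpha\big(bv+\tfrac12v^2\big),\qquad\partial_\tau v^2+\alpha\,\partial_y\big(\tfrac23v^3+bv^2\big)\le C(1+v^2).
\]
For small $\delta$, the function $(\delta-\Upsilon)_+$ has compact support in a small ball around the minimum. Let $O_\delta$ be the part of this ball where it is positive. It is an admissible test function, because $\partial_\tau\Upsilon\in L^2$ and $\partial_y\Upsilon\in L^4$. We get
\[
\int_{O_\delta}\big(\varsigma v^2+\tfrac\alpha6v^4\big)\le C\delta\int_{O_\delta}(1+v^2),
\]
and so $\int_{O_\delta}v^4\le C\delta|O_\delta|$. On the other hand $\int_{O_\delta}\partial_\tau\Upsilon=0$. This gives
\[
\varsigma_0|O_\delta|\le C\int_{O_\delta}(|v|+v^2)\le C\delta^{1/4}|O_\delta| ,
\]
which is impossible for small $\delta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{approx}}]
We work with the $+$ family, in the variables $\tau=V(t-s_n)$ and $y=x-\theta(t-t_n)$ on $Q$. Write $B=B^n_+$ and $\tilde W(\tau)=\sqrt\eps\,V^{-1}(W(t)-W(s_n))$. This is a Wiener process with variance parameter $\sigma^2=\eps/V^3\le1$, and $dB=h\cdot d\tilde W$ with $h$ evaluated at $x$. By (H1) and Kolmogorov's criterion in $H^3$, the $B^n_\pm$ are tight in $\mathcal C_L$.

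\emph{Step 1: reduction to polynomials.} By Lemma \ref{quartic}, $v_\pm=V^{-1}w_\pm1_\cN$ is $O_P(1)$ in $L^4(Q)$. By that lemma, (\ref{basic}) and H\"older's inequality, $\av{(1+\rho R^k)1_{\cN^c}}=O_P(V^{4-\delta})$ for all $k$ and all $\delta>0$.

Write $\simeq$ for equality up to $o_P(1)$ in $L^1(Q)$. Suppose that $|f|\le C(1+\rho R^k)$, and that $f=P(w)+O(|w|^{i+1})$ on $\cN$ with $P$ a homogeneous polynomial of degree $i\in\{1,2,3\}$. Then
\begin{equation}\label{poly}
V^{-i}f(U)\simeq P(v_+,v_-),\qquad\|V^{-i}f(U)\|_{L^{4/i}(Q)}=O_P(V^{-\delta}).
\end{equation}
Also $\|g-h\|_{L^4(Q)}=O_P(V)$ by (H2). Set
\[
a=\eta_1/V,\qquad F=J_1/V^2,\qquad E=\eta_2/V^2,\qquad G=J_2/V^3 .
\]
By Lemma \ref{special},
\[
a\simeq v_+,\qquad F\simeq\tfrac\alpha2v_+^2+\alpha'v_+v_-,\qquad E\simeq v_+^2,\qquad G\simeq\tfrac{2\alpha}3v_+^3+\alpha'v_+^2v_- .
\]

\emph{Step 2: removing the noise.} Let $\fn^\psi$ be the image of $V^{-2}\fm^\psi$ on $Q$. Its total variation is $O_P(1)$ for $\psi\in\cA$. From (\ref{ent}) and It\^o's product rule we get
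\begin{align}
\partial_\tau(a-B-X_1)+\partial_yF&=V\big(\tfrac{\sigma^2}2|g|^2\eta^{\Psi_1''}-\fn^{\Psi_1}\big),\label{P1}\\
\partial_\tau(E-2Ba+B^2-X_2)+\partial_y(G-2BF)&=-2F\partial_yB-\fn^{\Psi_2}+\mathfrak r,\label{P2}\\
\partial_\tau(\ell_--X_3)+\partial_yF_-&=0 .\label{P3}
\end{align}
Here $F_-=(\hat q^{\,\xi-\theta}-\theta\ell_-)/V\simeq-2\theta v_-$, and
\begin{gather*}
X_1=\int(\eta^{\Psi_1'}g-h)\cdot d\tilde W,\qquad X_3=V\int\rho g\cdot d\tilde W,\\
X_2=\int\Big(\frac{\eta^{\Psi_2'}-2\eta_1}V\,g+2a(g-h)-2B(\eta^{\Psi_1'}g-h)\Big)\cdot d\tilde W .
\end{gather*}
The remainder $\mathfrak r$ equals $\sigma^2\big(\frac12|g|^2\eta^{\Psi_2''}-2\eta^{\Psi_1'}g\cdot h+|h|^2\big)$ minus $2B$ times the right side of (\ref{P1}).

By (\ref{riem}), on $\cN$ we have
\[
\eta^{\Psi_1'}=1+O(|w|),\qquad\eta^{\Psi_2'}-2\eta_1=O(|w|^2),\qquad\eta^{\Psi_2''}=2+O(|w|).
\]
So $\mathfrak r$ and the right side of (\ref{P1}) are $o_P(1)$ in total variation. By (\ref{poly}), the integrands of $X_1,X_3$ are $O_P(V^{1/2})$ in $L^4(Q)$, and that of $X_2$ is $O_P(V^{1/2})$ in $L^2(Q)$. Stopping and the BDG inequality give
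\begin{equation}\label{X}
\sup_\tau\big(\|X_1\|_4+\|X_2\|_2+\|X_3\|_4\big)=O_P(V^{1/2}).
\end{equation}

Now let $\psi\in\cQ$ satisfy $\jmath(\psi)=0$. Then (\ref{riem}) gives $\hat\eta^\psi=O(|w|^3)$, $\hat q^\psi-\theta\hat\eta^\psi=O(|w|^4)$, $\eta^{\psi'}=O(|w|^2)$ and $\eta^{\psi''}=O(|w|)$. By the same estimates, every other term of the rescaled equation (\ref{ent}) vanishes. Hence
\begin{equation}\label{kernel}
\fn^\psi\to0\quad\text{in }\mathcal D'(Q),\text{ in probability.}
\end{equation}

From now on we argue pathwise, and it suffices to prove convergence along a subsequence of any given subsequence. We may assume that $B$ converges in $\mathcal C_L$, and we use the same letter for the limit. We may also assume that the monomials of degree at most $3$ in $v_\pm$ converge weakly. Let $v^{(i)}$ denote the weak limit of $v_+^i$.

By (\ref{basic}) and (\ref{X}), $f_n=a-B-X_1$ is the sum of a bounded sequence in $L^\infty_\tau L^2_y$ and a null sequence in $L^\infty_\tau L^1_y$. Its mean tends to $0$ uniformly. Moreover $F$ is bounded in $L^\infty_\tau L^1_y$. With (\ref{P1}), this makes $K*f_n$ asymptotically equicontinuous in $(\tau,y)$. So we may assume that it converges uniformly to a continuous function. Since $|\eta_1-\ell_+|\le Ce$ and $\ell_+$ is weakly continuous in time, $K*(\ell_+/V-B)$ has the same uniform limit on all of $[0,L]\times\T$.

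\emph{Step 3: strong convergence.} The pairs in (\ref{P1}) and (\ref{P3}) satisfy condition (a) of Lemma \ref{divcurl}. The pairs in (\ref{P1}) and (\ref{P2}) satisfy condition (b).

By (\ref{P3}), the weak limit of $v_-$ is independent of $y$. It has mean zero, so it vanishes. Combine (\ref{P3}) first with (\ref{P1}) and then with (\ref{P2}). Since $\ell_--X_3=O(V^{1/2})$ in $L^4(Q)$, (\ref{poly}) and (\ref{X}) give $(v_+-B)v_-\rightharpoonup0$ and $(v_+-B)^2v_-\rightharpoonup0$. Therefore
\[
F\rightharpoonup\tfrac\alpha2v^{(2)},\qquad G\rightharpoonup\tfrac{2\alpha}3v^{(3)} .
\]
Now combine (\ref{P1}) with (\ref{P2}). The terms containing $X_1$ or $X_2$ vanish, and
\[
(a-B)(G-2BF)-(E-2Ba+B^2)F=V^{-4}H-BG+B^2F .
\]
It follows that $V^{-4}H\to\frac{2\alpha}3v^{(1)}v^{(3)}-\frac\alpha2(v^{(2)})^2$ in $\mathcal D'(Q)$.

By Lemmas \ref{special}(b) and \ref{quartic}, $V^{-4}H\ge\frac\alpha6v_+^4$ up to $o(1)$ in $L^1$. So the Young measure $\nu_{\tau,y}$ of $v_+$ has fourth moment at most $4v^{(1)}v^{(3)}-3(v^{(2)})^2$. This says that
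\[
\iint(\xi-\zeta)^4\,\nu_{\tau,y}(d\xi)\,\nu_{\tau,y}(d\zeta)\le0 .
\]
Hence $v_+$ converges strongly in $L^3(Q)$ to some $z_+\in L^4(Q)$.

\emph{Step 4: identification of the limit.} For $\psi$ in the span of $\Psi_2$ and the $\varphi_k$, we may assume that $\fn^\psi$ has a weak limit. By (\ref{kernel}), this limit is a linear function of $\jmath(\psi)\in\R^3$. It is nonnegative for $\psi=\varphi_k$. By Lemma \ref{special}(c), it is therefore nonnegative for $\psi=\Psi_2$.

Passing to the limit in (\ref{P1}) and (\ref{P2}), we see that Lemma \ref{single} applies to
\[
\Phi=K*(z_+-B)-\frac\alpha2\int_0^\tau\ov{z_+^2}\,dr .
\]
Thus $z_+(\tau)=S_\tau(\Phi(0),B)$, where $\Phi(0)=\lim\Phi_+^n$. By (B3), $z^n_+\to z_+(L)$ in $L^2$. Also $V^{-1}\ell_+(U(t_n))\to z_+(L)$ in $\mathcal D'(\T)$. By reflection the same holds for the $-$ family, with a limit $z_-$.

\emph{Step 5: convergence at the final time.} By (\ref{poly}) and Step 3, $V^{-2}\cE\to\frac14\sum_\pm\|z_\pm(\tau)\|_2^2$ in $L^1(0,L)$. The limit is continuous at $\tau=L$. By Kolmogorov's criterion, we may include among our pathwise bounds a uniform H\"older bound in $\tau$ for $V^{-2}N(s_n,\cdot)$. Then (\ref{bal}) gives
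\begin{equation}\label{limsup}
\limsup V^{-2}\cE(t_n)\le\tfrac14\sum_\pm\|z_\pm(L)\|_2^2 .
\end{equation}
At time $t_n$, let $A_n=\{x:|w|\le V^{1/2}\}$. Outside $A_n$ we have $|\ell_\pm|\le CV^{-1/2}e$, so $V^{-1}\ell_\pm1_{A_n^c}\to0$ in $L^1$. On $A_n$ we have $e=\frac14(\ell_+^2+\ell_-^2)(1+o(1))$. So $V^{-1}\ell_\pm1_{A_n}$ converges to $z_\pm(L)$ weakly in $L^2$. By (\ref{limsup}) the convergence is strong, and $V^{-2}\cE(t_n)$ converges to the right side of (\ref{limsup}). This completes the proof.
\end{proof}

\section{Proof of the a priori energy bound}
We first show that a fixed fraction of the energy is dissipated within a bounded number of turnover times.

\begin{lemma}\label{diss}
There is $\delta\in(0,1)$ with the following property. If $V>0$, $\eps\le\delta^2V^3$ and $0<s<s+\frac1{\delta V}<T$, then
\[
\PP\Big(D\big(s,s+\tfrac1{\delta V}\big)\ge\delta V^2\,\Big|\,\mathcal F_s\Big)\ge\delta\qquad\text{a.s.\ on }\{V^2\le\cE(s)\le4V^2\}.
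\]
\end{lemma}
\begin{proof}
Suppose that this fails for $\delta=1/n$, for every $n\ge2$. Condition on the $\mathcal F_s$-measurable event where it fails. This preserves the equation after time $s$, which is all that we use. We obtain a sequence of solutions with
\[
V^2\le\cE(s)\le4V^2,\qquad\eps\le V^3/n^2,\qquad D(s,s+n/V)=o_P(V^2).
\]
By (\ref{bal}) and (\ref{noise}), all moments of $V^{-2}\sup\cE$ over $[s,s+n/V]$ are bounded, and
\begin{equation}\label{const}
\sup_{[s,s+n/V]}|\cE-\cE(s)|=o_P(V^2).
\end{equation}
We may assume that $V=V_n$ has a limit in $[0,\infty]$.

\emph{Case 1: $V\to0$.} Apply Theorem \ref{approx} with $s_n=s+1$ and $L=2/\alpha$. Here $B_\pm^n\to0$ in probability. By (B2)--(B3), $V^{-2}\cE(t_n)\le\frac18+o_P(1)$. This contradicts (\ref{const}).

In the remaining cases, let $\av\cdot$ be the average over $(s+1/V,s+n/V)\times\T$. Lemma \ref{mom} gives
\begin{equation}\label{moms}
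\E\av{\rho R^k}\le C_kV^k,\qquad\E\av{\rho^{\gamma+1}R^{k-1}}\le C_kV^{k+1},\qquad k=1,5,7,\dots
\end{equation}
Let $\psi_1,\psi_2$ be fixed elements of $C_c^\infty$ if $V$ is bounded, and such functions of $\xi/V$ if $V\to\infty$. Lemma \ref{inter}, with constant $n_i$, shows that the time average of $\cI(\psi_1,\psi_2)$ is $O_P(V/n)$. By (\ref{ent}), the oscillation in time of $\ov{\eta^{\psi_i}}$ is $o_P(1)$. Also $\av{|q^{\psi_i}|}=O_P(V)$. Hence
\begin{equation}\label{tartar}
\av{\Gamma(\psi_1,\psi_2)}=\av{\eta^{\psi_1}}\av{q^{\psi_2}}-\av{\eta^{\psi_2}}\av{q^{\psi_1}}+o_P(V).
\end{equation}
We argue pathwise, with a countable dense set of test functions.

\emph{Case 2: $V$ has a finite positive limit.} Along a subsequence, the laws of $(\rho,m)$ under $\av\cdot$ converge to a measure $\nu$. By (\ref{moms}) and Fatou's lemma, $\nu$ is carried by $\mathcal S$ and $\nu(\rho R^k)<\infty$ for all $k$. The functions in (\ref{tartar}), as well as $\rho$, $m$ and $e$, pass to the limit by uniform integrability. Near the vacuum we use $\rho u^2=\rho^{1/2}(\rho u^4)^{1/2}$ for this. Lemma \ref{red} and (H3) give $\nu=\delta_{U_*}$. Thus $\av e\to0$, which contradicts (\ref{const}).

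\emph{Case 3: $V\to\infty$.} Define probability measures $F_n$ on $\R$ and finite measures $\pi_n$ on $\R\times[0,\infty)$ by
\[
F_n(\psi)=\av{\eta^{\psi(\cdot/V)}},\qquad\pi_n(f)=V^{-2}\av{\rho^{\gamma+1}f(u/V,c/V)} .
\]
By (\ref{moms}) they converge along a subsequence, with all their moments, to measures $F$ and $\pi$. By (H3) and (\ref{const}), $F$ has mean $0$ and variance at least $2$. Furthermore
\[
\av{\rho c}^2\le\av{\rho^\gamma}\le\av{\rho^{\gamma+1}}^{\gamma/(\gamma+1)}=o(V^2),
\]
so $V^{-1}\av{q^{\psi(\cdot/V)}}\to F(\xi\psi)$. Use (\ref{tartar}) for the rescaled pair $(\psi,\xi\psi)$, together with (\ref{Gam}). This gives
\[
\theta\int\mathsf E\big[(Z-Z')^2\psi(u+cZ)\psi(u+cZ')\big]\pi(du,dc)=\iint(\xi-\zeta)^2\psi(\xi)\psi(\zeta)F(d\xi)F(d\zeta).
\]
By polarization, this is an equality of symmetric measures on $\R^2$.

The measure on the right does not charge the diagonal, so $\pi(\{c=0\})=0$. The measure on the left is then absolutely continuous. Since $F$ is not a Dirac mass, it follows that $F$ has no atoms. Let $F_{u,c}$ be the law of $u+cZ$. Dividing by $(\xi-\zeta)^2$, we obtain
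\[
F\otimes F=\theta\int c^{-2}F_{u,c}\otimes F_{u,c}\,\pi(du,dc).
\]
Testing with $(\psi-F(\psi))^{\otimes2}$ shows that $F_{u,c}=F$ for $\pi$-a.e.\ $(u,c)$. Hence $\pi=a\,\delta_{(0,c_*)}$ with $a,c_*>0$.

It remains to exclude this mixture of a dilute gas and one dense state. Put $r=\gamma+1$, $b=\kappa c_*^2$ and $\Sigma=V^{-2}(\rho u^2+\kappa\rho^\gamma)-b\rho$. The convergence of $\pi_n$ gives
\begin{equation}\label{two}
V^{-2}\av{\rho^r}\to a,\qquad\av{|m/V|^r+|\Sigma|^r}=o(V^2).
\end{equation}
Cut the time interval into pieces of length $1/V$. On each piece let $Y=\sqrt\eps\int\rho g\cdot dW$, started at the left endpoint. By the BDG inequality,
\[
\E\av{|Y/V|^r}\le C(\eps/V^3)^{r/2}\,\E\av{\rho^r}=o(V^2).
\]
So we may assume that $\av{|Y/V|^r}=o(V^2)$ along our sequence. In the time variable $\tau=Vt$ each piece is a unit square, on which (\ref{euler}) reads
\[
\partial_\tau\rho=-\partial_x(m/V),\qquad b\,\partial_x\rho=-\partial_\tau\big((m-Y)/V\big)-\partial_x\Sigma .
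\]
Ne\v cas' inequality \cite{Ne} states that $\|f\|_{L^r}\le C\|\nabla f\|_{W^{-1,r}}$ for mean-zero $f$ on the unit square, for $1<r<\infty$. Apply it to $\rho-1$ and sum over the pieces. We get $\av{|\rho-1|^r}=o(V^2)$. Since $V\to\infty$, this contradicts (\ref{two}).
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{energy}}]
Put $y(t)=\|\cE(t)\|_{L^p(\Omega)}$. Let $\eps\le\delta^2V^3$ and $r=1/(\delta V)$. Apply Lemma \ref{diss} with $2^jV$ for all $j\ge0$. On $\{\cE(s)\ge V^2\}$ we obtain
\[
\PP\big(D(s,s+r)\ge\delta\cE(s)/4\,\big|\,\mathcal F_s\big)\ge\delta .
\]
Define $\delta_1>0$ by $1-3\delta_1=(1-\delta^2/4)^{1/p}$. By (\ref{bal}) and (\ref{noise}),
\[
y(s+r)\le(1-3\delta_1)y(s)+V^2+C\big(\sqrt{\eps r\,y(s)}+\eps r\big).
\]
Choose $V^2=\delta_1y(s)$. Then there are constants $C_1,C_2$ such that
\begin{equation}\label{half}
y\big(s+C_1y(s)^{-1/2}\big)\le(1-\delta_1)y(s)\qquad\text{if }y(s)>C_2\eps^{2/3},
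\end{equation}
provided the time on the left is less than $T$.

Fix $t$ and put $r_0=\min(t/2,\eps^{-1/3})$. Start at $t-r_0$ and iterate (\ref{half}) as long as $y>C_3r_0^{-2}$, where $C_3\ge C_2$. The steps grow geometrically, so their total length is at most $CC_3^{-1/2}r_0$. For large $C_3$ this is less than $r_0$. Hence $y(s)\le C_3r_0^{-2}$ for some $s\in[t-r_0,t]$. Finally (\ref{bal}) and (\ref{noise}) give $y(t)\le C(y(s)+\eps r_0)\le Cr_0^{-2}$.
\end{proof}

\section{Ergodicity}
We now combine the two previous sections with the loss of memory in the Burgers equation.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
It suffices to consider arbitrary sequences $\eps_n\to0$, $t_n$ and $U_n\in\mathfrak S(\eps_n,t_n)$ with $V_nt_n\to\infty$, where $V_n=\eps_n^{1/3}$. Put
\[
\Xi_n=\big(V_n^{-1}\ell_+(U_n(t_n)),\ V_n^{-1}\ell_-(U_n(t_n)),\ V_n^{-2}\cE_n(t_n)\big)\in L^1(\T)^2\times\R .
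\]
By Proposition \ref{energy}, all moments of $\Xi_n$ are bounded.

Fix $L$ and let $s_n=t_n-L/V_n$. For large $n$, Proposition \ref{energy} gives (\ref{small}), so Theorem \ref{approx} applies. By the definition of $\Delta_L$,
\begin{equation}\label{forget}
\|z_\pm^n-S_L(0,B^n_\pm)\|_2\le\Delta_L(B^n_\pm).
\end{equation}
The pairs $(B_+^n,B_-^n)$ are centred Gaussian and tight in $\mathcal C_L^2$. For signs $\iota,\iota'$, the covariance of $B^n_\iota(\tau,y)$ and $B^n_{\iota'}(\tau',y')$ is
\[
\int_0^{\tau\wedge\tau'}h\Big(y+\iota\theta\,\frac{r-L}{V_n}\Big)\cdot h\Big(y'+\iota'\theta\,\frac{r-L}{V_n}\Big)dr .
\]
By periodicity it converges to $(\tau\wedge\tau')\int_\T h(y+\iota a)\cdot h(y'+\iota'a)\,da$, which is the covariance of (\ref{Bpm}). Hence $(B_+^n,B_-^n)$ converges in law to $(B_+^{(L)},B_-^{(L)})$.

The maps $S_L(0,\cdot)$ and $\Delta_L$ are continuous, and $\Xi_n$ does not depend on $L$. Let first $n\to\infty$ and then $L\to\infty$. Theorem \ref{approx}, (\ref{forget}) and Lemma \ref{1f1s} show that $\Xi_n$ converges in law to
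\[
\Big(z_+^*,\ z_-^*,\ \tfrac14\|z_+^*\|_2^2+\tfrac14\|z_-^*\|_2^2\Big).
\]
Together with the moment bounds, this proves (i) and (iii).

For (ii), let $\tilde U_n$ be driven by the same Wiener process as $U_n$. The forces $B_\pm^n$ are then the same for both solutions. Since $U-U_*$ is a linear function of $(\ell_+,\ell_-)$, Theorem \ref{approx} and (\ref{forget}) give
\[
V_n^{-1}\|U_n(t_n)-\tilde U_n(t_n)\|_1\le C\sum_\pm\Delta_L(B_\pm^n)+o_P(1).
\]
Again let $n\to\infty$ and then $L\to\infty$. The left side tends to $0$ in probability, and hence in every $L^p(\Omega)$ by the moment bounds.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{kolm}}]
By (H2), $\ov{\rho|g|^2}=\sum_k\|h_k\|_2^2+O(\cE^{1/2})$. So (\ref{bal}) and Proposition \ref{energy} give
\[
\frac2t\,\E D(t/2,t)=\frac\eps2\sum_k\|h_k\|_2^2+O\big(\eps^{4/3}+\eps^{2/3}/t\big).
\]
The error is $o(\eps)$, and Theorem \ref{main}(iii) yields the first claim.

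For the second claim, write $m=\frac12(\ell_++\ell_-)$ and use Theorem \ref{main}(i) with $p=2$. By (\ref{Bpm}), $\mu$ is invariant when its two components are translated in opposite directions. Hence the $j$-th Fourier coefficients of $z_+^*$ and $z_-^*$ are orthogonal in $L^2(\Omega)$, and the stated limit follows.
\end{proof}

\end{document}
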